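\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem*{Rks}{Remarks}

\def\AA{{\mathbf A}}
\def\CC{{\mathbf C}}
\def\GG{{\mathbf G}}
\def\LL{{\mathbf L}}
\def\PP{{\mathbf P}}
\def\QQ{{\mathbf Q}}
\def\ZZ{{\mathbf Z}}
\def\cL{{\mathcal L}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\ac}{ac}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title{The denominators of motivic Igusa zeta functions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\setcounter{section}{-1}
\numberwithin{equation}{section}

\section{Introduction}
Fix a $p$-adic field $K$, with valuation ring $R$ and residue field of
cardinality $q$, and a non constant polynomial $f$ in $m$ variables over $K$.
Igusa proved that
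\begin{equation}
Z(s)=\int_{R^m}|f(x)|^s\,|dx|
\end{equation}
is a rational function of $q^{-s}$ (see \cite{D}). When $f$ has coefficients in
$R$, the poles govern the number of solutions of $f=0$ modulo powers of the
maximal ideal. The largest pole measures the size of these numbers, and the
smallest one measures their divisibility by $q$.

\bigskip

Now let $k$ be a field of characteristic zero, $X$ a smooth connected
$k$-variety of dimension $m$, $W$ a subvariety of $X$, and $f:X\to\AA^1_k$ a
non constant morphism. For a character $\alpha$ of finite order, Denef and
Loeser \cite{DL1} defined a series $\int_W(f^s,\alpha)$ in $T=\LL^{-s}$, with
coefficients in a Grothendieck ring of Chow motives. Their main result,
\cite[Theorem 2.2.1]{DL1}, computes it on an embedded resolution
$\pi:Y\to X$ with components $E_i$ and numerical data $(N_i,\nu_i)$. For the
trivial character it reads
\begin{equation}\label{DL}
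\int_W f^s=\LL^{-m}\sum_I\,[E_I^\circ\cap\pi^{-1}(W)]
\prod_{i\in I}\frac{(\LL-1)\,\LL^{-\nu_i}T^{N_i}}{1-\LL^{-\nu_i}T^{N_i}}.
\end{equation}
Thus the series is rational, and its denominator is a product of factors
$1-\LL^{-\nu}T^N$. We call $\nu/N$ the \emph{slope} of such a factor; it
corresponds to the candidate pole $s=-\nu/N$. Many factors in (\ref{DL})
cancel, and one would like to know which slopes are really needed in
dimension $m$. Set
\begin{equation}
S_m=\Bigl(\QQ\cap\Bigl(0,\frac{m-1}{2}\Bigr]\Bigr)\cup
\Bigl\{\frac{m-1}{2}+\frac1h\Bigm| h=2,3,4,\dots\Bigr\}.
\end{equation}

Segers and Veys \cite{SV} proved that for $m=2$ and $m=3$ the poles of
topological zeta functions lie in $-S_m$, with similar statements in the
motivic case, and they predicted the same in every dimension. Segers
\cite{S1} treated $p$-adic zeta functions in these two dimensions. Lemahieu,
Segers and Veys \cite{LSV} showed that every element of $-S_m$ does occur as a
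pole. For $m\geq4$, the best general restriction known to us is the lower
bound $-m/2$, due to Segers \cite{S2}, and its motivic counterpart, due to
Segers, Van Proeyen and Veys \cite{SVV}.

\bigskip

In this paper we prove that \emph{for every $m\geq3$ the series
$\int_W(f^s,\alpha)$ has a denominator all of whose slopes lie in $S_m$}. No
smaller set has this property. We also identify the singularities responsible
for the slopes greater than $(m-1)/2$. They are exactly the simple
singularities, of types $A$, $D$ and $E$, and a simple singularity with
Coxeter number $h$ gives the slope $(m-1)/2+1/h$ (Theorem \ref{main}). In
particular,
\begin{quote}
\emph{$\int_Wf^s$ needs a slope greater than $(m-1)/2$ if and only if $W$
contains a simple singular point of $f^{-1}(0)$.}
\end{quote}
There is no hypothesis on the singularities of $f$. The result holds already
in the Grothendieck ring of varieties localized at $\LL$, with no completion
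or quotient. It confirms the prediction of Segers and Veys (Theorem
\ref{top}), and the proof also works over every $p$-adic field, whatever the
residue characteristic (Theorem \ref{padic}).

\bigskip

Section 1 fixes the notation and recalls order reduction and the recognition
of simple singularities. The main theorem is proved in section 2. As in
\cite{SV}, we follow the numerical data through a sequence of blowings up.
However we stop as soon as the hypersurface is smooth, because the further
blowings up needed to reach normal crossings are the ones that create
uncontrolled slopes. In their place we integrate over one variable and use
induction on the dimension (Proposition \ref{key}). This leaves finitely many
points of $X$, which are treated by local computations. Section 3 contains
the results on topological and $p$-adic zeta functions and on ideals, and ends
with two questions that we do not settle.

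\section{Grothendieck rings and singularities}
\subsection{Varieties with an invertible function}\label{ring}
Let $\Lambda$ be the Grothendieck group of $k$-varieties $V$ equipped with a
morphism $u:V\to\GG_m$, localized at $\LL=[\AA^1,1]$. It is a ring for the
product $[V,u][V',u']=[V\times V',uu']$. We write $[V]$ for $[V,1]$, and we
denote by $\varepsilon$ the map $[V,u]\mapsto[V]$.

For a real number $\beta\geq1$, let $\Lambda_\beta$ be the subring of
$\Lambda[[T]]$ generated by $\Lambda[T]$ and the series
$(1-\LL^{-\nu}T^N)^{-1}$, where $N,\nu$ are positive integers with
$\nu\leq\beta N$. These denominators have their coefficients in
$\ZZ[\LL^{\pm1}]$. Hence a $\ZZ[\LL^{\pm1}]$-linear map, applied to the
coefficients of a series, never creates new denominators. This applies to
$\varepsilon$, and to the map which regards a variety over a finite extension
of $k$ as a $k$-variety. It also applies to the map
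$[V,u]\mapsto[V,u^*\cL_\alpha]$ of \cite[1.4]{DL1}, with values in the
Grothendieck ring of Chow motives.

For a Chow motive $M$ we set $P(M)=\sum_i(-1)^i\dim H^i(M)\,v^i$, using
$\ell$-adic cohomology over $\bar k$. Thus $P(\LL)=v^2$.

\subsection{Zeta functions}
Let $Y$ be a smooth variety of pure dimension $n$, $F$ a regular function on
$Y$, and $\Delta$ an effective divisor supported in $F^{-1}(0)$. Let $W$ be a
variety with morphisms $W\to Y$ and $u:W\to\GG_m$. Denote by $\cL_l(Y)$ the
scheme of arcs modulo $t^{l+1}$, and by $\ac$ the first non zero coefficient
of a power series. For $l\geq j,e$, let $X^l_{j,e}\subset W\times_Y\cL_l(Y)$
be the locus where $\ord F=j$ and $\ord\Delta=e$. We set
$$
Z_W(F,\Delta)=\sum_{j,e\geq0}\,[X^l_{j,e},\,u\cdot\ac F]\;
\LL^{-(l+1)n-e}\,T^j\ \in\ \Lambda[[T]].
$$
Each term is independent of $l$, and for given $j$ only finitely many $e$
occur. We omit $\Delta$ when it is zero, and $u=1$ unless otherwise stated.
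By its definition in \cite[2.1]{DL1}, $\int_W(f^s,\alpha)$ is the image of
$Z_W(f)$ under $[V,u]\mapsto[V,u^*\cL_\alpha]$.

We shall use the following standard properties.
\begin{enumerate}
\item[(Z1)] $Z_W(F,\Delta)$ is additive in $W$.
\item[(Z2)] It does not change when $Y$ is replaced by an \'etale $Y$-scheme
to which $W$ lifts. For a rational point $x$, the series $Z_x(F)$ depends only
on the formal germ of $F$ at $x$.
\item[(Z3)] If $\pi:Y_1\to Y$ is the blowing up of a smooth subvariety of
$F^{-1}(0)$, then
$Z_W(F,\Delta)=Z_{W\times_YY_1}(F\circ\pi,\pi^*\Delta+K_{Y_1/Y})$.
\end{enumerate}
The last one is the change of variables formula; see \cite[Lemma 2.2.3]{DL1}
and \cite[Lemma 3.4]{DL2}. No completion is needed, since the order of the
jacobian is bounded on $\{\ord F=j\}$.

In \'etale coordinates an arc with given origin is a tuple of power series, and
prescribing the coefficients of $t^0,\dots,t^j$ in one of them gives a factor
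$\LL^{-j-1}$. For instance, when $\psi$ runs through all power series, the
function $t\psi$ contributes
$$
C=[\GG_m,z]\,\frac{\LL^{-1}T}{1-\LL^{-1}T}\ \in\ \Lambda_1,
$$
where $z$ is the coordinate on $\GG_m$.

\subsection{Order reduction}
We need the following form of Hironaka's theorem. It is the resolution of the
marked ideal $(\mathcal O(-D),2)$; see \cite[Theorem 3.69]{K} or \cite{W}.

\begin{theorem}\label{order}
Let $Y$ be a smooth $k$-variety, $E$ a simple normal crossings divisor, and
$D$ an effective divisor. There is a finite sequence of operations of the
following kind after which $D$ is smooth or empty. One blows up a smooth
connected centre which has normal crossings with $E$ and along which $D$ has
multiplicity at least $2$. If $\pi$ is the blowing up and $E'$ its exceptional
divisor, one replaces $E$ by $\pi^{-1}(E)\cup E'$ and $D$ by $\pi^*D-2E'$.
\end{theorem}

Centres of codimension one are allowed, and $D$ may have components in common
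with $E$. At the end $D$ need not be transversal to $E$.

\subsection{Simple singularities}
A closed point $x$ of $f^{-1}(0)$ is \emph{simple} if, over $\bar k$, the
formal germ of $f$ at $x$ is one of Arnold's singularities $A_j$ ($j\geq1$),
$D_j$ ($j\geq4$), $E_6$, $E_7$, $E_8$ \cite{A}. Its Coxeter number $h(x)$ is
then $j+1$, $2j-2$, $12$, $18$, $30$ respectively. Simple points are isolated
singular points, so they are finite in number.

Let $w=(w_1,\dots,w_n)$ and $d$ be positive integers, and put
$|w|=\sum w_i$. We say that a power series $g$ is \emph{of type $(w;d)$} if
all its monomials have weight at least $d$. We then denote by $g_d$ its part
of weight $d$. The next lemma is the beginning of Arnold's classification. We
include the proof in order to keep track of the ground field.

\begin{lem}\label{class}
Assume $m\geq3$, and let $x$ be a rational singular point of the divisor of
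$f$. If $x$ is simple, then {\rm (a)} holds. Otherwise {\rm (b)} or {\rm (c)}
holds.
\begin{enumerate}
\item[(a)] In suitable formal coordinates $f$ is of type $(w;d)$, where all
$w_i<d$, the origin is the only critical point of $f_d$, and
$|w|/d=(m-1)/2+1/h(x)$.
\item[(b)] Near $x$, the reduced singular locus of $f^{-1}(0)$ is a smooth
curve.
\item[(c)] The formal germ of $f$ is $a_1z_1^2+\dots+a_{m-n}z_{m-n}^2+g$, with
$a_i\in k^\times$ and $g$ the germ of a regular function on a smooth variety
of dimension $n\geq3$. In suitable \'etale coordinates $g$ is of type $(w;d)$
with $|w|/d\leq(n-1)/2$, and every non zero critical point of $g_d$ has a non
zero coordinate of weight $1$.
\end{enumerate}
\end{lem}

\begin{proof}
Choose \'etale coordinates in which the quadratic part of $f$ is
$Q=a_1z_1^2+\dots+a_{m-r}z_{m-r}^2$, with $a_i\neq0$. The equations
$\partial f/\partial z_i=0$ define near $x$ a smooth variety of dimension
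$r$. Let $G$ be the restriction of $f$ to it. It has order at least $3$, and
by the Morse lemma with parameters $f$ is formally $Q+G$.

If $r\geq3$, then (c) holds with $g=G$ and the type $(1,\dots,1;3)$. If $r=0$
we have $A_1$, of type $(1,\dots,1;2)$. If $r=1$, either $G=0$ and (b) holds,
or $G$ has order $j+1$ and we have $A_j$, with $G$ of type $(1;j+1)$.

Let $r=2$, and call the variables $\xi,y$. If $G$ has order at least $4$, then
(c) holds with $g=a_1z_1^2+G$ and the type $(2,1,1;4)$. If the cubic part of
$G$ has no multiple factor, we have $D_4$, with $G$ of type $(2,2;6)$.
Otherwise a linear change over $k$ turns the cubic part into $c\xi^2y$ or
$c\xi^3$, with $c\neq0$.

In the first case, $y^{-2}(\partial_\xi G)(y\xi',y)\equiv2c\xi'$ modulo $y$.
So $\partial_\xi G$ vanishes on a formal curve $\xi=\eta(y)$ with
$\ord\eta\geq2$. After translating $\xi$ by $\eta$, we have
$G=\xi^2H+G(0,y)$, where $H$ has linear part $cy$. If $G(0,y)=0$, then $H$ is
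a coordinate and (b) holds. If $G(0,y)$ has order $j-1\geq4$, we have $D_j$,
with $G$ of type $(j-2,2;2j-2)$.

In the second case, consider the coefficients of $y^4$, $\xi y^3$, $y^5$ in
this order. According to which is the first non zero one, we have $E_6$, $E_7$
or $E_8$, with $G$ of type $(4,3;12)$, $(6,4;18)$ or $(10,6;30)$. If all three
vanish, then (c) holds with $g=a_1z_1^2+G$ and the type $(3,2,1;6)$.

In the simple cases, (a) follows on doubling the type of $G$ and giving each
$z_i$ half of the new degree as its weight.
\end{proof}

\section{Denominators of motivic zeta functions}
\subsection{}
Let $X$, $f$ and $W$ be as in the introduction.

\begin{theorem}\label{main}
Assume $m\geq3$ and put $\beta=(m-1)/2$. Let $x_1,\dots,x_r$ be the simple
points of $f^{-1}(0)$ which lie in $W$.
\begin{enumerate}
\item[(1)] The series $Z_W(f)-\sum_iZ_{x_i}(f)$ belongs to $\Lambda_\beta$.
\item[(2)] For each $i$ there are positive integers $N,\nu$ with
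$\nu/N=\beta+1/h(x_i)$ such that
$(1-\LL^{-1}T)(1-\LL^{-\nu}T^N)\,Z_{x_i}(f)$ belongs to $\Lambda[T]$.
\item[(3)] For each $i$ and each real $v>1$, the rational function
$P(\int_Wf^s)$ of $T$ has a pole on the circle
$|T|=v^{2(\beta+1/h(x_i))}$. Hence the slope $\beta+1/h(x_i)$ cannot be
omitted from a denominator of $\int_Wf^s$.
\end{enumerate}
\end{theorem}

By \ref{ring}, assertions (1) and (2) pass to Chow motives and to all
characters. In particular we have the following statement.

\begin{cor}\label{slopes}
For $m\geq3$, the series $Z_W(f)$ and $\int_W(f^s,\alpha)$ become polynomials
in $T$ after multiplication by a product of factors $1-\LL^{-\nu}T^N$ with
$\nu/N\in S_m$.\qed
\end{cor}

The theorem will be deduced in \ref{proof} from a proposition and two lemmas.

\subsection{Induction on the dimension}
Fix a real number $\beta\geq1$. A \emph{$\beta$-datum} consists of a smooth
variety $Y$ of pure dimension $n$, a simple normal crossings divisor
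$E=\sum_{i\in J}E_i$, an effective divisor $D$, a regular function $F$ and a
divisor $\Delta$, with
$$
\dv F=\sum_{i\in J}N_iE_i+N_0D,\qquad
\Delta=\sum_{i\in J}(\nu_i-1)E_i+\kappa D.
$$
Here $N_i,\nu_i,N_0\geq1$ and $\kappa\geq0$ are integers, and we require
\begin{equation}\label{ineq}
\nu_i\leq\beta N_i\quad(i\in J),\qquad\kappa\leq\beta(N_0-1).
\end{equation}

\begin{prop}\label{key}
Consider a $\beta$-datum of dimension $n\leq2\beta+1$. There is a finite set
$\Sigma$ of closed singular points of $D$, disjoint from $E$, such that
$Z_W(F,\Delta)\in\Lambda_\beta$ for every $W\to Y\setminus\Sigma$ and every
$u:W\to\GG_m$. If $n\leq2\beta$, one can take $\Sigma$ empty.
\end{prop}

\begin{proof}
We use induction on $n$, the case $n=0$ being trivial.

\emph{Step 1: reduction to smooth $D$.} Consider one of the blowings up of
Theorem \ref{order}. Let $c$ be the codimension of the centre, and $I$ the set
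of $i$ such that $E_i$ contains the centre. Transform $F$ and $\Delta$ as in
(Z3). The old numerical data are unchanged, and those of the new divisor are
$$
N=\sum_{i\in I}N_i+2N_0,\qquad \nu=\sum_{i\in I}\nu_i+c-|I|+2\kappa .
$$
By (\ref{ineq}) we have $\nu-\beta N\leq c-|I|-2\beta$. So we obtain a
$\beta$-datum again, except possibly when $c=n>2\beta$ and $I$ is empty.

In the exceptional case the centre is a closed point outside the current
divisor $E$. The previous blowings up are isomorphisms near such a point, so
its image in $Y$ is a singular point of the original $D$ outside the original
$E$. Let $\Sigma$ be the set of these images. Over $Y\setminus\Sigma$ the
exceptional case never occurs. By (Z3), it therefore suffices to prove that
$Z_W(F,\Delta)\in\Lambda_\beta$ for all $(W,u)$ when $D$ is smooth or empty.

\emph{Step 2: normal crossings.} By (Z1) and noetherian induction we may take
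$W$ irreducible and shrink it at will. So we may assume that $W$ maps into
$E_i$ for $i$ in some set $I$, and misses the other $E_i$. We may assume too
that it either maps into $D$ or misses $D$. After shrinking $Y$, choose an
equation $\delta$ of $D$ and \'etale coordinates $(y_i)_{i\in I}$, $(z_j)$
with $E_i=\{y_i=0\}$.

Suppose that $W$ misses $D$, or that some $\partial\delta/\partial z_j$ is
invertible on $W$. Then $F$ is a unit times a monomial in \'etale coordinates
vanishing on $W$. Hence $Z_W(F,\Delta)$ is an element of $\Lambda$ times a
product of series $\tau_i/(1-\tau_i)$, where
$$
\tau_i=\LL^{-\nu_i}T^{N_i}\quad(i\in I),\qquad
\tau_0=\LL^{-\kappa-1}T^{N_0}.
$$
Since $\beta\geq1$, we have $\kappa+1\leq\beta N_0$, and all these series lie
in $\Lambda_\beta$.

\emph{Step 3: separating a variable.} As $D$ is smooth, in the remaining case
$W$ maps into $D$, and we may assume that $\partial\delta/\partial y_1$ is
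invertible on $Y$ for some index $1\in I$. The coordinates other than $y=y_1$
define a map $Y\to\AA^{n-1}$ which is \'etale on $E_1$ and on $D$. Put
$Y'=E_1\times_{\AA^{n-1}}D$. This is smooth of dimension $n-1$, and $W$ maps
to it diagonally. Let $g$ be the pull back to $Y'$ of the function $-y$ on
$D$. It vanishes on $W$.

The variety $Y''=Y\times_{\AA^{n-1}}Y'$ is \'etale over $Y$, and also over
$\AA^1\times Y'$ by means of $y$. The projection $Y'\to D$ gives a section of
$Y''\to Y'$, along which we lift $W$. The pull back of $D$ and the divisor
$y+g=0$ are both smooth and contain this section, so they agree near it. By
(Z2), after absorbing a unit into $u$, we may thus assume that
$Y=\AA^1\times Y'$, $D=\{y+g=0\}$, and
$$
F=y^{N_1}(y+g)^{N_0}F',\qquad F'=\prod_{i\in I\setminus\{1\}}y_i^{N_i}.
$$
Put $\Delta'=\sum_{i\in I\setminus\{1\}}(\nu_i-1)\dv y_i$ on $Y'$, and
$$
N'=N_0+N_1,\qquad\kappa'=\kappa+\nu_1,\qquad\tau=\LL^{-\kappa'}T^{N'}.
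$$
Adding two of the inequalities (\ref{ineq}) gives
\begin{equation}\label{new}
1\leq\kappa'\leq\beta(N'-1).
\end{equation}

\emph{Step 4: integration over $y$.} Fix an arc on $Y'$ with origin in $W$,
along which $\ord g=b\geq1$ and $\ac g=\gamma$. We let $y$ run through the
series without constant term, and compute the contribution of
$y^{N_1}(y+g)^{N_0}$ and of $(\nu_1-1)E_1+\kappa D$. Up to the common factor
$\LL^{-1}$, it is
$$
\begin{array}{ll}
[\GG_m,z^{N'}]\,\tau^j&\text{if }\ord y=j,\ 1\leq j<b,\\[3pt]
[\GG_m\setminus\{-1\},\gamma^{N'}z^{N_1}(1+z)^{N_0}]\,\tau^b
&\text{if }\ord y=\ord(y+g)=b,\\[3pt]
[\GG_m,\gamma^{N'}z^{N_1}]\,\tau^b\tau_1^l&\text{if }\ord y=b+l,\ l\geq1,\\[3pt]
[\GG_m,\gamma^{N'}(-1)^{N_1}z^{N_0}]\,\tau^b\tau_0^l
&\text{if }\ord(y+g)=b+l,\ l\geq1.
\end{array}
$$
Here $z=\ac y$ in the first line, $z=\ac y/\gamma$ in the next two, and
$z=\ac(y+g)/\gamma$ in the last. These are isomorphisms of varieties of
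truncated arcs over the corresponding varieties for $Y'$.

In the first line write $\sum_{1\leq j<b}\tau^j=(\tau-\tau^b)/(1-\tau)$, and
replace $z$ by $\gamma z$ in the term containing $\tau^b$. Summing over the
arcs of $Y'$, we obtain
\begin{equation}\label{rec}
Z_W(F,\Delta)=A\,Z_W(F',\Delta')+B\,Z_W(F'g^{N'},\Delta'+\kappa'\dv g),
\end{equation}
where $\LL A=[\GG_m,z^{N'}]\,\tau/(1-\tau)$ and
\begin{multline*}
\LL B=[\GG_m\setminus\{-1\},z^{N_1}(1+z)^{N_0}]
+\frac{[\GG_m,z^{N_1}]\,\tau_1}{1-\tau_1}\\
+\frac{[\GG_m,(-1)^{N_1}z^{N_0}]\,\tau_0}{1-\tau_0}
-\frac{[\GG_m,z^{N'}]}{1-\tau}.
\end{multline*}
Modulo a given power of $T$ this involves only a finite partition, because all
arcs with $b$ large or infinite contribute $A$. On a component of $Y'$ where
$g$ vanishes identically, the second term of (\ref{rec}) is absent.

By (\ref{new}), $A$ and $B$ belong to $\Lambda_\beta$. Again by (\ref{new}),
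the two zeta functions on the right of (\ref{rec}) come from $\beta$-data on
$Y'$, with $D=0$ and $D=\dv g$ respectively. Since $n-1\leq2\beta$, they
belong to $\Lambda_\beta$ by induction.
\end{proof}

\subsection{Weights}
Part (1) of the next lemma is the familiar stationary phase computation for
semiquasihomogeneous functions (compare \cite{Z}).

\begin{lem}\label{weights}
Let $g$ be a power series in $n$ variables, of type $(w;d)$.
\begin{enumerate}
\item[(1)] Assume that the origin is the only critical point of $g_d$ and that
all $w_i<d$. Then $(1-\LL^{-1}T)(1-\LL^{-|w|}T^d)\,Z_0(g)\in\Lambda[T]$.
Moreover, if $\mu_j$ is the measure of the set of arcs centred at the origin
with $\ord g\geq j$, then for positive $j\equiv1\pmod d$ we have
\begin{equation}\label{mu}
\mu_{j+1}-\LL^{-1}\mu_j=(1-\LL^{-1})\,\LL^{-n-(j-1)|w|/d}.
\end{equation}
\item[(2)] If $g$ is as in Lemma \ref{class} {\rm (c)}, then
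$Z_0(g)\in\Lambda_{(n-1)/2}$.
\end{enumerate}
\end{lem}

\begin{proof}
For a non zero arc $\varphi$ centred at the origin, put
$a=\min_i\ord\varphi_i/w_i$. We can write uniquely
$$
\varphi_i=\ell_i\,t^{aw_i}+t^{\lfloor aw_i\rfloor+1}\psi_i,
$$
where $\ell_i=0$ if $aw_i\notin\ZZ$, the vector $\ell$ is non zero, and the
$\psi_i$ are arbitrary power series. The arcs with given $(a,\ell)$ have
measure $\LL^{-e(a)}$, where $e(a)=\sum_i(\lfloor aw_i\rfloor+1)$.

If $g_d(\ell)\neq0$, then $\ord g(\varphi)=ad$ and
$\ac g(\varphi)=g_d(\ell)$.

Suppose that $g_d(\ell)=0$ and $\partial_ig_d(\ell)\neq0$. Then
$g(\varphi)=t^{\lfloor ad\rfloor+1}H(\psi)$, where $H$ is a power series in
$t$ with coefficients polynomial in $\psi$. The series
$\partial_ig(\varphi)$ begins with $\partial_ig_d(\ell)\,t^{a(d-w_i)}$. Hence
$a(d-w_i)$ is an integer, and
$\partial H/\partial\psi_i\equiv\partial_ig_d(\ell)$ modulo $t$. We may
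therefore take $H$ in place of $\psi_i$ as a coordinate on truncated arcs.
These arcs contribute $\LL^{-e(a)}T^{\lfloor ad\rfloor}C$.

Let $U\subset\AA^n\setminus\{0\}$ be a subvariety containing no critical point
of $g_d$, and let $U_a\subset U$ be defined by $\ell_i=0$ for
$aw_i\notin\ZZ$. By the above, the arcs with $\ell\in U$ contribute
$$
\sum_{a>0}\LL^{-e(a)}\Bigl([U_a\cap\{g_d\neq0\},g_d]\,T^{ad}
+[U_a\cap\{g_d=0\}]\,T^{\lfloor ad\rfloor}C\Bigr).
$$
Only finitely many $a$ in $(0,1]$ occur, and replacing $a$ by $a+1$ multiplies
the summand by $\LL^{-|w|}T^d$. So this sum has denominator
$(1-\LL^{-1}T)(1-\LL^{-|w|}T^d)$.

(1) Taking $U=\AA^n\setminus\{0\}$ gives the first assertion. For the second,
arcs with $ad<j$ contribute nothing to $\mu_{j+1}-\LL^{-1}\mu_j$. Indeed,
either $\ord g<j$, or $H$ is a coordinate and $\lfloor ad\rfloor+1\leq j$. The
value $a=j/d$ does not occur, since no $jw_i/d$ is an integer. The remaining
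arcs satisfy $\ord g\geq j+1$ and have measure $\LL^{-e(j/d)}$. Finally
$e(j/d)=n+(j-1)|w|/d$.

(2) We may assume $g\neq0$. Put $\beta=(n-1)/2\geq1$. Let $U$ be the set of
non zero vectors whose coordinates of weight $1$ all vanish. It contains no
critical point of $g_d$, so its contribution lies in $\Lambda_\beta$.

Divide the other arcs according to the first index $i$ with $w_i=1$ and
$\ell_i\neq0$. For each such $i$ substitute
$$
x_i=y,\qquad x_j=y^{w_j}x'_j\quad(j\neq i)
$$
in the given \'etale coordinates, the neighbourhood being shrunk so that only
one point lies over the origin. By base change we get a smooth variety $Y$
with a divisor $E=\{y=0\}\simeq\AA^{n-1}$. The arcs in question correspond
bijectively to the arcs of $Y$, not contained in $E$, whose origin lies in
$$
W'=\{y=0,\ x'_j=0\text{ for all }j<i\text{ with }w_j=1\}.
$$
The jacobian is $y^{|w|-1}$, and the pull back $F$ of $g$ is divisible by
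$y^d$. By the change of variables formula the contribution is
$Z_{W'}(F,(|w|-1)E)$. This comes from a $\beta$-datum in which $E$ has
numerical data $(d,|w|)$, and $N_0=1$, $\kappa=0$. As $W'\subset E$,
Proposition \ref{key} applies.
\end{proof}

\subsection{Adding a square}
The following is a weak form of the Thom--Sebastiani principle; see
\cite{DL3}, and \cite{AGGL} for suspension formulas. We give a direct proof
in the ring $\Lambda$.

\begin{lem}\label{square}
Let $g$ be a power series in $n$ variables without constant term, and let
$a\in k^\times$. If $Z_0(g)\in\Lambda_\beta$, then
$Z_0(ay^2+g)\in\Lambda_{\beta+1/2}$, where $y$ is a new variable.
\end{lem}

\begin{proof}
Write $Z_0(g)=\sum_{j\geq1}A_jT^j$. The measure of $\{\ord g>j\}$ is
$b_j=\LL^{-n}-\sum_{i\leq j}\varepsilon(A_i)$. Define
$\ZZ[\LL^{\pm1}]$-linear endomorphisms of $\Lambda$ by
\begin{align*}
\Theta[V,u]&=[\{az^2+u\neq0\}\subset V\times\GG_m,\ az^2+u],\\
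\Psi[V,u]&=[\{az^2+u=0\}\subset V\times\GG_m].
\end{align*}
Comparing $2\ord y$ with $\ord g$ gives
\begin{multline*}
\LL\,Z_0(ay^2+g)=\sum_{j\geq1}A_j\,\LL^{-\lfloor j/2\rfloor}T^j\\
+\sum_{i\geq1}\Bigl([\GG_m,az^2]\,b_{2i}+\Theta(A_{2i})+\Psi(A_{2i})\,C\Bigr)
\LL^{-i}T^{2i}.
\end{multline*}
The first sum comes from $\ord g<2\ord y$, and the term in $b_{2i}$ from
$2i=2\ord y<\ord g$. The last two terms come from $2i=2\ord y=\ord g$, without
or with cancellation of the leading coefficients. In the case of cancellation,
write $y=t^i(z+t\psi)$. Since $2az\neq0$, we may replace $\psi$ by the
coordinate $t^{-2i-1}(ay^2+g)$, and this gives the factor $C$.

Write $Z_0(g)$ with a denominator made of factors $1-\LL^{-2\nu}T^{2N}$, with
$\nu\leq\beta N$. Its even and odd parts have the same denominator. The even
part of $\sum b_jT^j=(\LL^{-n}-\varepsilon Z_0(g))/(1-T)$ needs only the
further factor $1-T^2$. The sums above arise from these series by linear maps
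and the substitution $T^2\mapsto\LL^{-1}T^2$, which adds $1/2$ to every slope.
\end{proof}

\subsection{Proof of Theorem \ref{main}}\label{proof}
A closed point may be treated as a rational point over its residue field, by
(Z2) and \ref{ring}. So (2) follows from Lemma \ref{class} (a) and Lemma
\ref{weights} (1).

For (1), apply Proposition \ref{key} with $Y=X$, $E=\emptyset$, $D=\dv f$,
$N_0=1$ and $\kappa=0$. By (Z1), it remains to show that
$Z_x(f)\in\Lambda_\beta$ for each $x\in\Sigma$ which is not simple. In case
(c) of Lemma \ref{class}, this follows from Lemma \ref{weights} (2) and $m-n$
applications of Lemma \ref{square}. In case (b), blow up the singular curve
near $x$. We get a $\beta$-datum whose divisor $E$ has numerical data
$(2,m-1)$ and contains the fibre over $x$. So (Z3) and Proposition \ref{key}
give the assertion.

For (3), fix $v>1$, apply $P$ throughout, and put $q=v^2$ and
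$\sigma_i=\beta+1/h(x_i)$. By (1) we may replace $W$ by $\{x_1,\dots,x_r\}$,
since the remainder has no pole with $|T|>q^\beta$. Let $Z(T)$ be the
resulting rational function, and $\mu_j$ the total measure of
$\{\ord f\geq j\}$ over these points. Then
$\sum_j\mu_jT^j=(\mu_0-TZ(T))/(1-T)$.

Rescale the weights so that $d$ is the same at all the $x_i$. By (\ref{mu}),
\begin{equation}\label{pos}
\sum_{j\equiv1\ (d)}(\mu_{j+1}-q^{-1}\mu_j)\,T^j
=(1-q^{-1})\,q^{-m}\sum_{i=1}^r\frac{[k(x_i):k]\;T}{1-q^{-d\sigma_i}T^d}.
\end{equation}
Suppose $Z$ had no pole on the circle $|T|=q^{\sigma_i}$. Then neither would
$\sum_j(\mu_{j+1}-q^{-1}\mu_j)T^j$, nor the left side of (\ref{pos}), which is
obtained from it by averaging over $d$-th roots of unity. But the right side
has a pole at $T=q^{\sigma_i}$, since all its numerators are positive
there.\qed

\section{Other zeta functions}
\subsection{Relation with topological zeta functions}
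Let $k=\CC$. With the notation of (\ref{DL}), the topological zeta functions
are
$$
Z^{(d)}_{{\rm top},W}(s)=\sum_I\chi\bigl(E_I^\circ\cap\pi^{-1}(W)\bigr)
\prod_{i\in I}\frac1{N_is+\nu_i},
$$
where $I$ runs over the sets such that $d$ divides $N_i$ for all $i\in I$.

\begin{theorem}\label{top}
Let $m\geq3$. Every pole of $Z^{(d)}_{{\rm top},W}(s)$ less than $-(m-1)/2$ is
simple, and equals $-(m-1)/2-1/h(x)$ for some simple point $x\in W$. The set
of all poles of topological zeta functions in dimension $m$ is exactly
$-S_m$. No proper subset of $S_m$ can replace it in Corollary \ref{slopes}.
\end{theorem}

\begin{proof}
Let $\alpha$ have order $d$. In $P(\int_W(f^s,\alpha))$ put $v=e^{\theta/2}$
and $T=e^{-\theta s}$, and call the result $G(\theta,s)$. By
\cite[Theorem 2.2.1]{DL1}, $G$ is a polynomial in the functions
$(e^\theta-1)/(e^{\theta(N_is+\nu_i)}-1)$, with coefficients holomorphic in
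$\theta$. Hence for any real $s_0$ the function $(s-s_0)^mG$ is holomorphic
near $(0,s_0)$. Moreover $G(0,s)=Z^{(d)}_{{\rm top},W}(s)$, as in
\cite[Proposition 2.3.1]{DL1}.

The coefficients of the Laurent expansion of $G$ at $s=s_0$ are thus
holomorphic in $\theta$. If one of them vanishes for all small $\theta>0$, it
vanishes at $\theta=0$. So a pole of $G(0,s)$ is a pole of at least the same
order of $G(\theta,s)$ for some $\theta>0$. The first assertion now follows
from Theorem \ref{main} (1) and (2), and it shows that all poles lie in
$-S_m$.

Conversely, by \cite{LSV}, every element $-\sigma$ of $-S_m$ is a pole of the
topological zeta function of a polynomial in $m$ variables. By the argument
just given, the slope $\sigma$ then occurs in every denominator of the
corresponding motivic series.
\end{proof}

\subsection{Relation with $p$-adic zeta functions}
Specializing Theorem \ref{main} would require good reduction. We avoid this
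by repeating the proof. Let $K$ be any finite extension of $\QQ_p$, $\chi$ a
character of $R^\times$, and $\Phi$ a locally constant function with compact
support on $K^m$. Put $\omega(z)=\chi(\ac z)|z|^s$, where $\ac$ is now defined
by means of a uniformizer.

\begin{theorem}\label{padic}
Let $m\geq3$ and let $f\in K[x_1,\dots,x_m]$ be non constant. If $s_0$ is a
pole of $\int\Phi\,\omega(f)\,|dx|$ with ${\rm Re}\,s_0<-(m-1)/2$, then $s_0$
is a simple pole, and ${\rm Re}\,s_0=-(m-1)/2-1/h(x)$ for some simple point
$x\in K^m$ in the support of $\Phi$.
\end{theorem}

\begin{proof}
Put $\beta=(m-1)/2$, and call a rational function of $q^{-s}$ \emph{good} if
it has no pole with ${\rm Re}\,s<-\beta$. We first prove the analogue of
Proposition \ref{key}: for a $\beta$-datum over $K$ of dimension at most
$2\beta+1$, and a top degree form $\eta$ with divisor $\Delta$, the integral
$\int_{Y(K)}\Phi\,\omega(F)\,|\eta|$ is good whenever the test function $\Phi$
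vanishes on $\Sigma$.

Steps 1 to 3 are unchanged. Indeed, \'etale maps are local isomorphisms on
$K$-points, and units give locally constant factors. In Step 4 put
$\omega_1=\omega^{N_1}|\cdot|^{\nu_1-1}$,
$\omega_0=\omega^{N_0}|\cdot|^\kappa$ and
$\omega'=\omega^{N'}|\cdot|^{\kappa'}$. For a test function $\phi$ on $K$ and
$\gamma\neq0$, we have
$$
\int\phi(y)\,\omega_1(y)\,\omega_0(y+\gamma)\,|dy|
=\omega'(\gamma)\int\phi(\gamma z)\,\omega_1(z)\,\omega_0(1+z)\,|dz|.
$$
This is locally constant in $\gamma$. Its values are good, since the
singularities at $z=0$ and $z=-1$ give the slopes $\nu_1/N_1$ and
$(\kappa+1)/N_0$. For large $|z|$ the integrand is
$\phi(\gamma z)\,\omega'(z)/|z|$. Summing a geometric series, of slope
$\kappa'/N'$, we find that for small $\gamma$ the left side is
$A+B\omega'(\gamma)$ with $A$ and $B$ good. For $\gamma=0$ it is $A$. This
replaces (\ref{rec}) locally on $Y'(K)$, and the induction ends as before.

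We are left with $\Phi$ supported in an arbitrarily small neighbourhood of a
singular point $x\in K^m$. In case (b) of Lemma \ref{class} we blow up the
singular curve, as in \ref{proof}. In cases (a) and (c) there are \'etale
coordinates in which $f$ itself is of some type $(w;d)$, obtained by
truncating the formal coordinates. In case (c) we double the type of $g$ and
give each $z_i$ half of the new degree as its weight, so that
$|w|\leq\beta d$.

Partition $K^m\setminus\{0\}$ according to the first $i$ for which
$|x_i|^{1/w_i}$ is maximal, and to the class $c$ of $x_i$ in the finite group
$K^\times/K^{\times w_i}$. Fix a representative of each class. Each piece is
covered, with constant finite degree, by
$$
x_i=cy^{w_i},\qquad x_j=y^{w_j}x'_j\quad(j\neq i),
$$
where $y\neq0$ and $x'$ runs through a compact open set. The jacobian is a
constant times $y^{|w|-1}$, and $f$ becomes $y^d\delta$ with $\delta$ regular.
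The pull back of $\Phi$ is supported as close to $E=\{y=0\}$ as we wish.

In case (c) we have a $\beta$-datum, and the support avoids its set $\Sigma$,
so the integral is good. In case (a) the divisor $\delta=0$ is smooth and
transversal to $E$ near $E$, by Euler's identity for $f_d$. So the poles are
simple, with real part $-1$ or $-|w|/d=-\beta-1/h(x)$.
\end{proof}

\subsection{Ideals}
For a non zero ideal $\mathfrak a=(f_1,\dots,f_c)$ on $X$, define
$Z_W(\mathfrak a)$ like $\varepsilon Z_W(f)$, with $\min_i\ord f_i$ in place
of $\ord f$.

\begin{cor}
If $2\leq c<m$, then $Z_W(\mathfrak a)$ has a denominator all of whose slopes
lie in $S_{m+c-1}$.
\end{cor}

\begin{proof}
Let $\mathfrak b$ be the locally principal ideal on $X\times\PP^{c-1}$ defined
by $\sum y_if_i$. On the arcs of $X$ along which $f_i$ has minimal order, we
can take $\sum_jy_jf_j/f_i$ as a homogeneous coordinate in place of $y_i$.
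Integrating over $\PP^{c-1}$ then gives
$$
Z_{W\times\PP^{c-1}}(\mathfrak b)
=\frac{1-\LL^{-c}T}{1-\LL^{-1}T}\;Z_W(\mathfrak a).
$$
Corollary \ref{slopes} applies to the left side, chart by chart, and $c$
belongs to $S_{m+c-1}$.
\end{proof}

\begin{Rks}
(1) A simple singularity is quasihomogeneous, so $-|w|/d$ is a root of its
Bernstein polynomial and gives an eigenvalue of its monodromy. Theorem
\ref{main} therefore proves the motivic monodromy conjecture
\cite[2.4]{DL1}, even in its strong form, for all poles less than $-(m-1)/2$.
We do not prove it for the other poles. Other ranges of poles are studied in
\cite{BSZ} and \cite{E}.

(2) It is natural to ask whether every pole of order $r$ which is less than
$-(m-r)/2$ has the form $-(m-r)/2-1/h$, with $h$ a positive integer. For $r=1$
this is proved above. For $r=m$ it is a theorem of Laeremans and Veys
\cite{LV}, sharpened by Nicaise and Xu \cite{NX}. We have not been able to
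settle the intermediate cases.
\end{Rks}

\end{document}
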